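\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\red}{/\!\!/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Mat}{Mat}

\title{Normality of symplectic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

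\begin{document}

\begin{abstract}
Kraft and Procesi studied nilpotent orbit closures by presenting them as quotients of the zero fibre of a moment map. We consider this construction for any symplectic representation of any complex reductive group. We prove that an explicit inequality between weights and roots, the `good or ugly' condition of gauge theory, forces the moment map to be flat and the quotient scheme to be normal, with symplectic singularities. For every flat moment map, we show that normality of the quotient is decided in codimension $2$, and is equivalent to two linear relations among the Laurent coefficients of a Molien--Weyl integral.
\end{abstract}

\maketitle

\section{Introduction}

Many singular spaces in representation theory are obtained by dividing the zero fibre of a moment map by a reductive group. One of the first things to ask about such a space is whether it is normal. Kraft--Procesi presented the nilpotent orbit closures of classical type in this way. In type $A$ these are always normal~\cite{kp}; for the orthogonal and symplectic groups normality can fail, but only if it fails in codimension $2$~\cite{kp2}. For quivers, Crawley-Boevey determined when the moment map is flat~\cite{cb1} and proved that the reduced quotient is normal~\cite{cb2}. Bellamy--Schedler~\cite{bs} showed that it has symplectic singularities, and Zhou~\cite{zhou} that the quotient scheme is reduced in the flat case.

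Much less is known for general groups. Apart from special families, such as tori, $SL_2$ and certain polar representations~\cite{hss1,bllt}, the main results concern cotangent bundles, under hypotheses which make the zero fibre itself normal~\cite{hss1,hss2,fl}. Normality before taking the quotient is also the route proposed by Achar--Henderson--Jones~\cite{ahj} for the enhanced nilpotent cone. However, a normal quotient often comes from a zero fibre which is not even irreducible. Our aim is to give criteria which apply to the quotient directly, for all reductive groups.

Let $G$ be a complex reductive group, possibly disconnected, and let $(V,\omega)$ be a symplectic $G$-module. The moment map $\mu:V\to\fg^*$ is given by $\langle\mu(v),\xi\rangle=\frac12\omega(\xi v,v)$. We write $\Lambda$ for its scheme-theoretic zero fibre, and put
\[
X=V\red G=\Spec\C[\Lambda]^G,\qquad d=d(G,V)=\dim V-2\dim G.
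\]
The scheme $X$ is the \emph{symplectic quotient}, and $d$ is its expected dimension. A cocharacter $\beta:\C^\times\to G$ decomposes any $G$-module $U$ into weight spaces $U_j$. Set
\[
|U|_\beta=\sum_{j>0}j\dim U_j,\qquad \Delta(\beta)=|V|_\beta-2|\fg|_\beta.
\]
We call $V$ \emph{positive} if $\Delta(\beta)>0$ for every nontrivial $\beta$. Since $\Delta$ is piecewise linear on the cocharacters of a maximal torus, this amounts to finitely many inequalities.

\begin{thm}\label{thm:main}
If $V$ is positive, then $\mu$ is flat, and $X$ is a reduced, normal, Gorenstein variety of dimension $d$ with symplectic singularities.
\end{thm}

Positive modules are the `good or ugly' gauge theories of Gaiotto--Witten~\cite{gw}, and $X$ is the Higgs branch of the theory. Nakajima~\cite{nak} compared positivity with flatness of $\mu$ in examples. For modules of cotangent type, positivity says that the Coulomb branch~\cite{bfn}, which always has symplectic singularities~\cite{bel}, is a cone for its standard grading. Theorem~\ref{thm:main} shows that the same condition controls the Higgs branch.

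Without positivity, we obtain necessary and sufficient conditions. Let $K\subset G$ be a maximal compact subgroup with Haar probability measure $dg$. If $\mu$ is flat, the Koszul complex shows that the Hilbert series of $\C[X]$ is
\[
P(t)=\int_K\frac{\det(1-t^2g\,|\,\fg)}{\det(1-tg\,|\,V)}\,dg,
\]
a rational function which can be computed from the characters of $V$ and $\fg$.

\begin{thm}\label{thm:criterion}
The map $\mu$ is flat if and only if $\dim X=d$. Suppose that this holds, and write $P(t)=\sum_{j\ge0}\gamma_j(1-t)^{j-d}$.
\begin{enumerate}
\item We have $\gamma_1\le0$, with equality if and only if $X$ is reduced.
\item If $X$ is reduced, then $\gamma_2\le\gamma_3$, with equality if and only if $X$ is normal.
\item $X$ is normal if and only if it is normal in codimension $2$.
\end{enumerate}
\end{thm}

If $\Lambda$ contains a closed orbit with finite stabilizer, then $X$ has a component of dimension $d$, so it cannot be normal unless $\mu$ is flat. For such modules, Theorem~\ref{thm:criterion} therefore answers the normality question completely. The logical relations are shown in Figure~\ref{fig:impl}. The equations $\gamma_1=0$ and $\gamma_2=\gamma_3$ were noticed for circle quotients by Herbig--Seaton~\cite{hs}, and were related to the Gorenstein property in~\cite{hhs}.

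\begin{figure}
\[
\xymatrix@R=18pt{
*+[F]{\txt{$V$ is positive}} \ar@{=>}[d]^{\txt{\ Section~\ref{sect:positive}}} \\
*+[F]{\txt{$X$ is normal of dimension $d$}} \ar@{<=>}[d]^{\txt{\ Sections~\ref{sect:dim} and~\ref{sect:codim2}}} \\
*+[F]{\txt{$\mu$ is flat and $X$ is normal in codimension $2$}} \ar@{<=>}[d]^{\txt{\ Section~\ref{sect:hilbert}}} \\
*+[F]{\txt{$\mu$ is flat, $\gamma_1=0$ and $\gamma_2=\gamma_3$}}
}
\]
\caption{}\label{fig:impl}
\end{figure}

We use two main tools. The first is the codimension inequality of Kraft--Procesi which is singled out in~\cite[Remark~6.7]{ahj}. It fails for the enhanced quiver varieties studied there, but we will see that it holds for every flat moment map. The second is a self-duality of the invariant Koszul complex of a positive module, which we derive from Van den Bergh's theorem on modules of covariants~\cite{vdb}. Related weight bounds have been applied to moment maps of quivers by P\u{a}durariu--Toda~\cite{pt}. A comparison of degrees on the two sides of this duality excludes both components of excess dimension and nilpotent functions.

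\begin{exam}\label{exam:intro}
Let $G=SL_2$ and $V=\C^2\otimes\C^n$, where $\C^n$ carries a nondegenerate quadratic form. Then $d=2n-6$, the value of $\Delta$ on a coroot is $n-4$, and $X$ is the subscheme of $\mathfrak{so}_n$ defined by $p^2=0$ and $p\wedge p=0$. The moment map is flat for $n\ge3$. For $n\ge5$ the module is positive, and $X$ is the closure of the minimal nilpotent orbit. For $n=4$ we have
\[
P(t)=(1-t)^{-2}+(1+t)^{-2}-1,\qquad \gamma_1=0,\qquad \gamma_3-\gamma_2=1,
\]
and $X$ is a union of two quadric cones meeting at a point. For $n=3$ we have $P(t)=1+3t^2$ and $\gamma_1=-6$, and $X$ is a non-reduced point.
\end{exam}

Section~\ref{sect:review} recalls the local structure of symplectic quotients. Section~\ref{sect:dim} contains the dimension estimate and the flatness criterion. The duality is proved in Section~\ref{sect:ivt} and is used in Section~\ref{sect:positive} to prove Theorem~\ref{thm:main}; several families of positive modules are also given there. The last two sections complete the proof of Theorem~\ref{thm:criterion}, which does not depend on Theorem~\ref{thm:main}.

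Our arguments require characteristic zero. They do not decide normality when every component of $X$ has dimension greater than $d$, as happens for the commuting scheme of a reductive Lie algebra (for which see~\cite{lny}).

\section{Moment Maps and Slices}\label{sect:review}

In this section, we set up notation and collect the standard facts which let us pass from $V$ to smaller symplectic modules.

\subsection{Notation}

Let $\Phi:\Lambda\to X$ be the quotient map. It is surjective, and each fibre contains a unique closed orbit. Scaling on $V$ makes $\Lambda$ and $X$ into cones, whose vertices we denote by $0$. Every component of $\Lambda$ has dimension at least $\dim V-\dim G$. By homogeneity, $\mu$ is flat if and only if $\dim\Lambda=\dim V-\dim G$, and then $\Lambda$ is a complete intersection. The scheme $X$ depends only on the image of $G$ in $Sp(V)$, and it is the quotient of $V\red G^\circ$ by the finite group $G/G^\circ$.

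For a graded module $M$, we write $P_M(t)$ for its Hilbert series, $M^\vee$ for its graded dual, and $M(a)$ for the shift with $M(a)_k=M_{a+k}$. A \emph{graded sheaf} is a sheaf which is equivariant for scaling.

A normal variety has \emph{symplectic singularities}~\cite{bea} if its smooth locus carries a symplectic form which extends to a regular form on a resolution. By Namikawa~\cite[Theorem~6]{nam}, the extension property is automatic if the variety is Gorenstein with rational singularities.

\subsection{Slices}

Let $v\in\Lambda$ be a point with closed orbit. Its stabilizer $H$ is reductive, and $\fg v$ is isotropic, with $(\fg v)^\perp=\ker d\mu_v$. Decompose the symplectic $H$-module $W=(\fg v)^\perp/\fg v$ as $W^H\oplus N$. We call $(H,N)=(G_v,N_v)$ the \emph{slice module} at $v$, and write $\Phi_N:\Lambda_N\to X_N$ for the quotient map attached to it. As $H$-modules,
\begin{equation}\label{eqn:slice}
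V\cong W^H\oplus N\oplus\fg/\fh\oplus(\fg/\fh)^*.
\end{equation}
The following is obtained by restricting the symplectic slice theorem to the zero fibre. A subset is \emph{saturated} if it is a union of fibres of the quotient map.

\begin{thm}[\cite{losev}; see also \cite{may}]\label{thm:slice}
There is a $G$-equivariant isomorphism of complex-analytic spaces between saturated neighbourhoods of $v$ in $\Lambda$ and of $[1,0]$ in $G\times_H(W^H\times\Lambda_N)$, inducing the identity on $W$. In particular, the germ of $X$ at $\Phi(v)$ is isomorphic to that of $W^H\times X_N$ at $0$.
\end{thm}

We refer to these isomorphisms as \emph{charts}. They respect the possibly non-reduced structures. They exist equally for the zero fibre of the moment map of any smooth affine Hamiltonian $G$-variety, with the tangent space at $v$ in place of $V$.

\begin{lem}\label{lem:inherit}
Every slice module of a positive module is positive.
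\end{lem}
\begin{proof}
The $H$-modules $\fg$ and $\fh$ are self-dual, and hence so is $\fg/\fh$. For a cocharacter $\beta$ of $H$, \eqref{eqn:slice} therefore gives $|N|_\beta-2|\fh|_\beta=|V|_\beta-2|\fg|_\beta$.
\end{proof}

\subsection{Strata}\label{sect:strata}

Partition $X$ according to the conjugacy class of the stabilizer of the closed orbit in each fibre. By Luna's theorem the pieces are locally closed and finite in number. Their connected components, with the reduced structure, are the \emph{strata}. They are stable under scaling.

In a chart, the stratum $S$ through $\Phi(v)$ is $W^H\times\{0\}$, and every other stratum is the product of $W^H$ with a subset of $X_N$. Hence $S$ is smooth, the slice module is constant along $S$ up to isomorphism, and the closure of a stratum is a union of strata. The union $C_S$ of the closed orbits over $S$ is a smooth subvariety of $\Lambda$, given in a chart by $G/H\times W^H$. The restriction of $\omega$ to $C_S$ descends to a symplectic form on $S$, homogeneous of degree $2$. In particular, all strata have even dimension, so $\overline S\smallsetminus S$ has codimension at least $2$ in $\overline S$. By \eqref{eqn:slice},
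\begin{equation}\label{eqn:dslice}
d(H,N)=d-\dim S.
\end{equation}
Finally, $S$ is open in $X$ if and only if $X_N$ has only one point. The irreducible components of $X$ are the closures of the open strata.

\section{Dimension Estimates for the Zero Fibre}\label{sect:dim}

In this section, we bound the fibres of $\Phi$ and deduce the first assertion of Theorem~\ref{thm:criterion}. The starting point is an isotropy argument of the kind used for nilpotent varieties by Lusztig~\cite{lus} and Ginzburg~\cite{gin}.

\begin{lem}\label{lem:null}
We have $\dim\Phi^{-1}(0)\le\frac12\dim V$.
\end{lem}
\begin{proof}
For a cocharacter $\beta$, the sum $V_{\beta>0}$ of the positive weight spaces is isotropic. By the Hilbert--Mumford criterion, $\Phi^{-1}(0)$ is a finite union of sets $G\cdot Y$, where $Y$ is a smooth locally closed subvariety of some $\Lambda\cap V_{\beta>0}$. For $v\in Y$, the differential of the action map $G\times Y\to V$ at $(1,v)$ has image $\fg v+T_vY$. This space is contained in $\ker d\mu_v=(\fg v)^\perp$, and $T_vY$ is isotropic, so the whole space is isotropic. By equivariance, the differential has rank at most $\frac12\dim V$ everywhere. The lemma follows by generic smoothness.
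\end{proof}

\begin{prop}\label{prop:kp}
For every nonempty closed subset $Y\subset X$,
\[
\dim\Phi^{-1}(Y)\le\tfrac12(\dim V+\dim Y).
\]
\end{prop}
\begin{proof}
The fibre over a point of a stratum $S$ is $G\times_H\Phi_N^{-1}(0)$. By Lemma~\ref{lem:null} and \eqref{eqn:slice}, its dimension is at most
\[
\dim G/H+\tfrac12\dim N=\tfrac12(\dim V-\dim S).
\]
Since $\dim(Y\cap S)\le\dim S$, the preimage of $Y\cap S$ has dimension at most $\frac12(\dim V+\dim(Y\cap S))$.
\end{proof}

\begin{thm}\label{thm:flat}
Every component of $X$ has dimension at least $d$. Moreover, $\mu$ is flat if and only if $\dim X=d$. In that case, for every closed $Y\subset X$,
\begin{equation}\label{eqn:kp}
\codim_\Lambda\Phi^{-1}(Y)\ge\tfrac12\codim_XY.
\end{equation}
\end{thm}
\begin{proof}
Let $S$ be an open stratum, with slice module $(H,N)$. Then $\Lambda_N=\Phi_N^{-1}(0)$ as sets, so
\[
\dim N-\dim H\le\dim\Lambda_N\le\tfrac12\dim N.
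\]
Thus $d(H,N)\le0$, which by \eqref{eqn:dslice} says that $\dim S\ge d$.

If $\dim X=d$, Proposition~\ref{prop:kp} gives $\dim\Lambda\le\frac12(\dim V+d)=\dim V-\dim G$. So $\mu$ is flat, and the same proposition gives \eqref{eqn:kp}.

Conversely, suppose that $\mu$ is flat. By Theorem~\ref{thm:slice}, $\dim\Lambda_N=\dim N-\dim H$, so the equations of $\Lambda_N$ form a regular sequence. Let $\cD$ be the Weyl algebra of $N$ with its Bernstein filtration. Symmetrization lifts the components of the moment map to a Lie algebra homomorphism $\fh\to\cD$. Filter the Chevalley--Eilenberg complex $\cD\otimes\bigwedge^\bullet\fh$ by placing $\fh$ in degree $2$. Its associated graded complex is the Koszul resolution of $\C[\Lambda_N]$, so $\gr(\cD/\cD\fh)=\C[\Lambda_N]\ne0$. Bernstein's inequality now gives $\dim\Lambda_N\ge\frac12\dim N$. Hence $d(H,N)\ge0$, and $\dim S=d$.
\end{proof}

\section{Invariant Theory for the Koszul Complex}\label{sect:ivt}

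Throughout this section $G$ is connected and $V$ is positive. We do not yet know that $\mu$ is flat, so we must keep track of all the homology of the Koszul complex. Put
\[
A_j=H_j\bigl(\C[V]\otimes{\textstyle\bigwedge^\bullet}\fg\bigr)^G,
\]
where $\fg$ is placed in degree $2$ and the differential is given by $\mu$. Then $A_0=\C[X]$, and each $A_j$ is a finitely generated graded $A_0$-module. By construction,
\begin{equation}\label{eqn:degrees}
\text{$A_j$ is concentrated in degrees at least $2j$.}
\end{equation}

For $G$-modules $E$ and $U$, let $M_E(U)=(\C[E]\otimes U)^G$. We need the following result.

\begin{thm}[Van den Bergh]\label{thm:vdb}
Let $E$ be a self-dual $G$-module containing a closed orbit with finite stabilizer. Suppose that every weight $\chi$ of $U$ satisfies
\[
\langle\chi,\beta\rangle<|E|_\beta-|\fg|_\beta
\]
for all nontrivial cocharacters $\beta$ of a maximal torus. Then $M_E(U)$ is a Cohen--Macaulay module over $\C[E]^G$.
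\end{thm}

This is the self-dual case of \cite[Theorem~1.3]{vdb}; see also \cite[\S4.4]{svdb}. The condition there is that, for each highest weight $\chi$ of $U^*$, the weight $\chi+2\rho$ is a combination of the weights of $E$ with coefficients in $(-1,0]$, where $2\rho$ is the sum of the positive roots. For $E$ as above, these combinations form the open polytope defined by $\langle\,\cdot\,,\beta\rangle<|E|_\beta$. Our hypothesis is unchanged by replacing $U$ with $U^*$, and it implies that condition because $\langle2\rho,\beta\rangle\le|\fg|_\beta$.

To avoid any assumption on the generic orbits in $V$, we enlarge $V$. Choose an embedding $G\subset SL_m$, let $G$ act on $\Mat_m$ by left multiplication, and put
\[
Y=\Mat_m\oplus\Mat_m^*,\qquad E=V\oplus Y,\qquad R=\C[E]^G.
\]
The determinants on the two summands of $Y$ give invariants $\delta_1,\delta_2\in R$. On the saturated open set $E^\circ$ where one of them is nonzero, $G$ acts freely. So its orbits there are closed, and $E^\circ\to E^\circ/G$ is a principal bundle. Thus $R$ has dimension $n=\dim E-\dim G$. Let $\omega_R$ be its graded canonical module.

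\begin{lem}\label{lem:dual}
For every $G$-module $U$,
\[
\Hom_R(M_E(U),\omega_R)\cong M_E(U^*)(-\dim E).
\]
These isomorphisms are natural with respect to equivariant maps between the free modules $\C[E]\otimes U$.
\end{lem}
\begin{proof}
The elements $\delta_1,\delta_2$ form a regular sequence on $\C[E]\otimes U$, and hence on its direct summand $M_E(U)$. In particular, the complement of $E^\circ/G$ in the normal variety $\Spec R$ has codimension $2$. Both sides are therefore the modules of sections of their restrictions to $E^\circ/G$. There $M_E(U)$ is the vector bundle associated to $U$, and the canonical bundle is associated to $\det E^*\otimes\det\fg$. The latter is the trivial $G$-module placed in degree $\dim E$, since $G$ is connected and $E$ and $\fg$ are self-dual.
\end{proof}

Let $F=\fg\oplus Y^*$, with its summands in degrees $2$ and $1$. Let
\[
K_\bullet=M_E({\textstyle\bigwedge^\bullet}F)
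\]
be the invariant part of the Koszul complex of the map $E\to F^*$, $(v,y)\mapsto(\mu(v),y)$. The equations $y=0$ form a regular sequence, so $H_j(K_\bullet)=A_j$.

\begin{prop}\label{prop:duality}
In the derived category of graded $R$-modules,
\[
\RHom_R(K_\bullet,\omega_R[n])\cong K_\bullet[d](-d).
\]
\end{prop}
\begin{proof}
For a weight $\chi$ of $\bigwedge^jF$ and a nontrivial cocharacter $\beta$, positivity gives
\[
\langle\chi,\beta\rangle\le|\fg|_\beta+|Y|_\beta<|V|_\beta-|\fg|_\beta+|Y|_\beta=|E|_\beta-|\fg|_\beta.
\]
By Theorem~\ref{thm:vdb}, the torsion-free modules $K_j$ are maximal Cohen--Macaulay. So the left-hand side is computed by applying $\Hom_R(-,\omega_R)$ termwise.

Let $c=\dim F$. Then $\det F$ is the trivial module in degree $2\dim G+\dim Y$, and Lemma~\ref{lem:dual} gives
\[
\Hom_R(K_j,\omega_R)\cong K_{c-j}(2\dim G+\dim Y-\dim E)=K_{c-j}(-d).
\]
With the usual signs these isomorphisms commute with the differentials, by the self-duality of a Koszul complex. It remains to note that $n-c=d$.
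\end{proof}

The next consequence is the heart of the proof of Theorem~\ref{thm:main}.

\begin{cor}\label{cor:point}
If $X$ has only one point, then $d=0$ and $\C[X]=\C$.
\end{cor}
\begin{proof}
All the $A_j$ are finite-dimensional. On finite-dimensional graded modules, $\RHom_R(-,\omega_R[n])$ is the graded dual. Taking cohomology in degree $0$ in Proposition~\ref{prop:duality}, we obtain
\[
A_0^\vee\cong A_e(e),\qquad\text{where }e=-d.
\]
Since $A_0\ne0$, we have $e\ge0$. The left-hand side lies in degrees at most $0$, while by \eqref{eqn:degrees} the right-hand side lies in degrees at least $e$. Hence $e=0$ and $A_0$ is concentrated in degree $0$.
\end{proof}

\section{Quotients of Positive Modules}\label{sect:positive}

\subsection{Normality and symplectic singularities}

We will use the criterion of Flenner~\cite{fle} and Watanabe~\cite{wat}: a normal, Cohen--Macaulay, positively graded $\C$-algebra has rational singularities if it does so away from the vertex and its canonical module lies in positive degrees.

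\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S$ be an open stratum with slice module $(H,N)$. The cone $N\red H^\circ$ is finite over $X_N$, so it has only one point. By Lemma~\ref{lem:inherit} and Corollary~\ref{cor:point}, $d(H,N)=0$ and $\C[X_N]=\C$. Thus $\dim S=d$, and the scheme $X$ is smooth along $S$. It follows that $X$ has pure dimension $d$ and is smooth outside a subset of codimension at least $2$. By Theorem~\ref{thm:flat}, $\mu$ is flat.

We show by induction on $d$ that $X$ is normal with rational singularities. The case $d=0$ has just been proved, so let $d>0$. Both properties pass to quotients by finite groups, so we may assume that $G$ is connected. Since $\mu$ is flat, $K_\bullet$ is a resolution of $\C[X]$. Proposition~\ref{prop:duality} then says that $\C[X]$ is Gorenstein, with canonical module $\C[X](-d)$. By Serre's criterion, $X$ is reduced and normal; being a cone, it is irreducible.

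A point other than the vertex lies in a stratum of positive dimension. Its slice module is positive and has $d(H,N)<d$, by \eqref{eqn:dslice}. The inductive hypothesis and Theorem~\ref{thm:slice} show that $X\smallsetminus\{0\}$ has rational singularities. The canonical module is generated in degree $d>0$, so $X$ has rational singularities. This completes the induction.

Now let $G$ be arbitrary again. The complement of the open stratum has codimension at least $2$, so the symplectic form on that stratum extends to a symplectic form on the smooth locus of $X$. Its top power trivializes the canonical sheaf. Since rational singularities are Cohen--Macaulay, $X$ is Gorenstein, and Namikawa's theorem shows that it has symplectic singularities.
\end{proof}

\begin{cor}\label{cor:nonlinear}
Let $M$ be a smooth connected affine symplectic $G$-variety with equivariant moment map $\mu$. Suppose that $|T_vM|_\beta>2|\fg|_\beta$ whenever $v\in\mu^{-1}(0)$ has closed orbit and $\beta$ is a nontrivial cocharacter of $G_v$. Then $\Spec\C[\mu^{-1}(0)]^G$, if nonempty, is normal of pure dimension $\dim M-2\dim G$, with symplectic singularities.
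\end{cor}
\begin{proof}
All slice modules are positive, as in Lemma~\ref{lem:inherit}. By Theorems~\ref{thm:slice} and~\ref{thm:main}, the quotient is normal of the stated dimension, with rational singularities. The last paragraph of the preceding proof applies unchanged.
\end{proof}

In particular, for positive $V$ one may replace $0$ by any $\zeta\in(\fg^*)^G$, and $V$ by the semistable locus of any character of $G$. All the nonempty quotients so obtained are normal with symplectic singularities.

\subsection{Examples}

\begin{exam}
Consider the Kraft--Procesi variety $\Lambda_{(r_i)}$ of \cite[Section~4]{ahj}. Here $\dim U_i=r_0+\cdots+r_{i-1}$ with $r_0\le\cdots\le r_{t-1}$, and
\[
G=\prod_{i=1}^{t-1}GL(U_i),\qquad V=\bigoplus_{i=1}^{t-1}\Hom(U_i,U_{i+1})\oplus\Hom(U_{i+1},U_i).
\]
The distance between two integer weights is the number of half-integers separating them. So $\Delta(\beta)$ is a sum of contributions from half-integers $s$. If $a_i$ weights of $U_i$ are separated from $0$ by $s$, then $a_0=a_t=0$, and the contribution of $s$ is
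\[
\sum_{i=1}^{t-1}a_i(r_i-r_{i-1})+\sum_{i=0}^{t-1}(a_{i+1}-a_i)^2.
\]
This is positive unless all $a_i$ vanish. We recover the normality of nilpotent orbit closures in type $A$ without any analysis of nilpotent pairs.
\end{exam}

\begin{exam}
Let $V$ be the space of representations of a doubled quiver with dimension vector $\alpha$, and let $G=GL(\alpha)/\C^\times$. The same count shows that $V$ is positive if and only if $(\alpha',\alpha-\alpha')\le-1$ for all $0<\alpha'<\alpha$, where $(\,,)$ is the symmetrized Euler form. These inequalities are among the necessary conditions for flatness in \cite[Theorem~1.1]{cb1}. So for quivers, positivity is equivalent to flatness.
\end{exam}

\begin{exam}
Let $G$ be arbitrary, and let $U$ be any symplectic $G$-module with finite kernel. Then $V=\fg\oplus\fg^*\oplus U$ is positive, because $\Delta(\beta)=|U|_\beta$. Thus, identifying $\fg^*$ with $\fg$, the scheme
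\[
\{(x,y,u)\mid [x,y]+\mu_U(u)=0\}
\]
is a complete intersection, and its quotient is normal of dimension $\dim U$. For $G=GL_n$ and $U=\C^n\oplus(\C^n)^*$ this is due to Gan--Ginzburg~\cite{gg}, and $\Lambda$ then has $n+1$ components. For $G=Sp_{2n}$ and $U=\C^{2n}$ it is due to Losev~\cite{losev2}.
\end{exam}

\begin{rmk}
The weak inequality $\Delta\ge0$ implies none of flatness, normality and reducedness. For $V=\fg\oplus\fg^*\ne0$ we have $\Delta=0$, and $\mu$ is not flat. Example~\ref{exam:intro} with $n=4$ has $\Delta=0$ and is not normal. In that example, enlarge the group to $SL_2\times SO_2$, with $SO_2$ rotating two coordinates of $\C^4$. Then $\Delta(a,b)=|a+b|+|a-b|-2|a|\ge0$. The $SO_2$-invariants on the union of the two quadric cones form the ring $\C[h_1,h_2]/(h_1h_2)$, and the new equation is $h_1+h_2=0$. So $\C[X]\cong\C[h]/(h^2)$.
\end{rmk}

\section{Normality in Codimension $2$}\label{sect:codim2}

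We now drop the assumption of positivity. The next theorem contains Theorem~\ref{thm:criterion}(3), and does not assume flatness. The last step of its proof follows \cite{kp2} and \cite{cb2}.

\begin{thm}\label{thm:codim2}
Suppose that $X$ has a component $X_0$ of dimension $d$, and that the non-normal locus of $X$ meets $X_0$ in a set $Y$ of codimension at least $3$ in $X_0$. Then $\mu$ is flat and $X$ is normal.
\end{thm}
\begin{proof}
Put $\ell=\dim V-\dim G$. By Proposition~\ref{prop:kp}, $\Phi^{-1}(Y)$ is empty or has dimension at most $\ell-2$.

Let $\Lambda_0$ be the union of the components of $\Lambda$ which map into $X_0$; it is nonempty because $\Phi$ is surjective. Let $\Lambda_1$ be the union of the other components, and suppose that it is nonempty. The cone $\Lambda$ is cut out of $V$ by $\dim G$ equations, so Grothendieck's connectedness theorem \cite[Expos\'e~XIII, Th\'eor\`eme~2.1]{sga2} gives $\dim(\Lambda_0\cap\Lambda_1)\ge\ell-1$. As this intersection contains $0$, there is a point $v\in\Lambda_0\cap\Lambda_1$ with $\Phi(v)\notin Y$. Since $X$ is normal at $\Phi(v)$, it coincides with $X_0$ near that point. So every component of $\Lambda$ through $v$ maps into $X_0$, a contradiction.

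Hence $X=X_0$ as sets, and $\mu$ is flat by Theorem~\ref{thm:flat}. Now $\Lambda$ is Cohen--Macaulay and $\Phi^{-1}(Y)$ has codimension at least $2$ in it, so $\C[\Lambda]=\Gamma(\Lambda\smallsetminus\Phi^{-1}(Y),\cO)$. Taking invariants gives $\C[X]=\Gamma(X\smallsetminus Y,\cO)$, which is a normal domain.
\end{proof}

\begin{cor}
Suppose that $\Lambda$ contains a closed orbit with finite stabilizer, and that the slice modules of all strata of dimension $d-2$ are positive. Then $\mu$ is flat and $X$ is normal.
\end{cor}
\begin{proof}
Near the image of the given orbit, $X$ is a finite quotient of a vector space of dimension $d$. So there is an open stratum of dimension $d$ along which $X$ is smooth. By Theorem~\ref{thm:main}, its closure satisfies the hypotheses of Theorem~\ref{thm:codim2}.
\end{proof}

There is a parallel statement for reducedness.

\begin{prop}\label{prop:reduced}
If $\mu$ is flat and $X$ is reduced along its open strata, then $X$ is reduced.
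\end{prop}
\begin{proof}
Let $Y$ be the union of the other strata. By \eqref{eqn:kp}, $\Phi^{-1}(Y)$ has positive codimension in the Cohen--Macaulay scheme $\Lambda$. So $\C[X]$ embeds in the reduced ring $\Gamma(X\smallsetminus Y,\cO)$.
\end{proof}

\section{Laurent Coefficients of the Hilbert Series}\label{sect:hilbert}

In this section, we prove parts (1) and (2) of Theorem~\ref{thm:criterion}. We express $\gamma_1$ and $\gamma_3-\gamma_2$ as sums over strata, in which all terms have the same sign.

Put $u=1-t$. For an even integer $m$, write $f\equiv_mg$ if $f-g=O(u^{2-m})$ at $t=1$. If $M$ is a finitely generated graded $\C[X]$-module whose support has dimension at most $m-2$, then $P_M\equiv_m0$. So for any $M$, the class of $P_M$ modulo $\equiv_m$ depends only on the graded sheaf defined by $M$ on the union of the strata of dimension at least $m$. It is additive in exact sequences of such sheaves. In particular, a graded vector bundle $\cE$ on a stratum of dimension $m$ has a Hilbert series $P_\cE$, well defined modulo $\equiv_m$.

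\subsection{Vector bundles on a stratum}

Let $S$ be a stratum of dimension $m$. Since its boundary has codimension at least $2$, the ring $B=B_S=\Gamma(S,\cO)$ is the normalization of $\C[\overline S]$.

\begin{lem}\label{lem:stratum}
There are constants $c_S>0$ and $c_S'$ such that
\[
P_B(t)=c_Su^{-m}+c'_S(u^{2-m}+u^{3-m})+O(u^{4-m}).
\]
\end{lem}
\begin{proof}
Let $\fm$ be the ideal of the vertex. Graded local duality gives the identity of rational functions
\[
P_B(t^{-1})=\sum_i(-1)^iP_{H^i_\fm(B)^\vee}(t).
\]
The module $H^m_\fm(B)^\vee$ is the canonical module. It is isomorphic to $B(-m)$, being generated by the top power of the symplectic form. The other modules in the sum are supported on the non-Cohen--Macaulay locus. Over a stratum of codimension $2$ in $\overline S$, the charts show that $\Spec B$ is locally the product of a manifold and a normal surface. So that locus has codimension at least $4$, and
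\[
t^{-m}P_B(t^{-1})=P_B(t)+O(u^{4-m}).
\]
If $P_B=\sum b_ju^{j-m}$, the left-hand side is $\sum(-1)^jb_j(1-u)^{-j}u^{j-m}$. Comparing coefficients gives $b_1=0$ and then $b_2=b_3$. The leading coefficient $b_0$ of a Hilbert series is positive.
\end{proof}

We say that a graded vector bundle $\cE$ of rank $r$ on $S$ has \emph{weight} $k$ if $(\det\cE)^{\otimes2}$ has a nowhere vanishing homogeneous section of degree $2rk$.

\begin{lem}\label{lem:weight}
If $\cE$ has rank $r$ and weight $k$, then $P_\cE\equiv_m rc_S(u^{-m}-ku^{1-m})$.
\end{lem}
\begin{proof}
Let $M=\Gamma(S,\cE)$, a finitely generated $B$-module. Choose generically independent homogeneous elements $s_1,\dots,s_r\in M$, of degrees $a_1,\dots,a_r$. Dividing $(s_1\wedge\cdots\wedge s_r)^{\otimes2}$ by the nowhere vanishing section gives a nonzero $f\in B$ of degree $e=2(\sum a_i-rk)$. Let $T=M/\sum Bs_i$. At each prime of height one, the length of $B/fB$ is twice that of $T$. Hence $2P_T\equiv_mP_{B/fB}=(1-t^e)P_B$, and
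\[
P_M\equiv_m\Bigl(\sum_it^{a_i}+\tfrac12(1-t^e)\Bigr)P_B.
\]
The first factor is $r-rku+O(u^2)$, and $P_B\equiv_mc_Su^{-m}$ by Lemma~\ref{lem:stratum}.
\end{proof}

\subsection{The contribution of a slice}

Assume from now on that $\mu$ is flat. Let $(H,N)$ be the slice module of $S$. We define a finite-dimensional, nonnegatively graded vector space $E^S$ in two cases, using a tilde to denote normalization.
\begin{enumerate}
\item[(a)] If $\dim S=d$, let $E^S=\C[X_N]$.
\item[(b)] If $\dim S=d-2$ and $X$ is reduced, let $E^S=\widetilde{\C[X_N]}/\C[X_N]$.
\end{enumerate}
In case (b), $X_N$ is a reduced surface which is smooth away from its vertex.

\begin{prop}\label{prop:filtration}
Near $S$, the sheaf $\cO_X$ in case \textup{(a)}, or $\widetilde\cO_X/\cO_X$ in case \textup{(b)}, has a finite filtration by graded subsheaves whose $k$th quotient is a vector bundle $\cE_k$ on $S$ of rank $\dim E^S_k$ and weight $k$.
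\end{prop}
\begin{proof}
We work over $X\smallsetminus(\overline S\smallsetminus S)$. Let $\cI\subset\cO_\Lambda$ be the ideal of the variety $C=C_S$ of Section~\ref{sect:strata}, and put $F^k=(\Phi_*\cI^k)^G\subset\cO_X$, with $F^k=\cO_X$ for $k\le0$. In a chart, $F^k$ is generated by the elements of $\C[X_N]$ of degree at least $k$. So $\Spec_S\gr\cO_X$ is a locally trivial family over $S$ with fibre $X_N$. In case (a), take $\cE_k=\gr^k\cO_X$.

In case (b), filter $\widetilde\cO_X$ by normalizing the Rees algebra $\bigoplus_{k\in\mathbb Z}F^kz^k$. In a chart, the Rees algebra defines the product of $W^H\times X_N$ with an affine line, so this is the filtration by degree on $\widetilde{\C[X_N]}$. Hence $\gr\widetilde\cO_X$ is the normalization of $\gr\cO_X$. The induced filtration of $\widetilde\cO_X/\cO_X$ has quotients $\cE_k=\gr^k\widetilde\cO_X/\gr^k\cO_X$. In both cases the charts show that the filtration is finite and that $\cE_k$ is a vector bundle of the stated rank.

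To find its weight, we describe $\cE_k$ as an associated bundle. The spaces $N_v=\ker d\mu_v/T_vC$, for $v\in C$, form a symplectic vector bundle on $C$. By Theorem~\ref{thm:slice}, the fibre at $v$ of the normal cone of $C$ in $\Lambda$ is $\Lambda_{N_v}\subset N_v$. So the pullback of $\gr\cO_X$ to $C$ has fibre $\C[N_v\red G_v]$ at $v$.

Let $\overline H$ be the image of $H$ in $Sp(N)$, and let $\Gamma$ be its normalizer in $Sp(N)$. This is a reductive group which acts on $X_N$ and on each $E^S_k$. Let $\cP$ be the variety of pairs $(v,\phi)$, where $v\in C$ and $\phi:N\to N_v$ is a symplectic isomorphism carrying $\overline H$ to the image of $G_v$. Then $\cP\to C$ is a $G$-equivariant principal $\Gamma$-bundle, and the pullback of $\cE_k$ to $C$ is $\cP\times_\Gamma E^S_k$. For $s\in\C^\times$, the spaces $N_{sv}$ and $N_v$ are the same subquotient of $V$, and scaling by $s$ induces multiplication by $s$ between them. So scaling acts on $\cP\times_\Gamma E^S_k$ through $(v,\phi)\mapsto(sv,\phi)$, with $E^S_k$ placed in degree $k$.

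We claim that the character $(\det E^S_k)^{\otimes2}$ of $\Gamma$ is trivial. Let $\Gamma_c$ be a maximal compact subgroup of $\Gamma$. Since $\overline H$ is normal in $\Gamma$, the intersection $\Gamma_c\cap\overline H$ is maximal compact in $\overline H$. The group $\Gamma_c$ lies in a compact form of $Sp(N)$, so it commutes with an antilinear automorphism $j$ of $N$ satisfying $\omega(jx,jy)=\overline{\omega(x,y)}$. The map $f\mapsto\overline{f\circ j}$ is an antilinear graded automorphism of $\C[N]$ commuting with $\Gamma_c$. It fixes the components of the moment map given by the Lie algebra of $\Gamma_c\cap\overline H$, and these generate the ideal of $\Lambda_N$. It therefore induces antilinear $\Gamma_c$-equivariant automorphisms of $\C[X_N]$ and of $E^S_k$. So $\det E^S_k$ takes real values on $\Gamma_c$, necessarily $\pm1$. The claim follows, since $\Gamma_c$ is Zariski dense in $\Gamma$.

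A nonzero element of $(\det E^S_k)^{\otimes2}$ now defines a nowhere vanishing $G$-invariant section of the pullback of $(\det\cE_k)^{\otimes2}$ to $C$, of degree $2k\dim E^S_k$. It descends to $S$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
The flatness criterion is part of Theorem~\ref{thm:flat}, and (3) follows from Theorem~\ref{thm:codim2}.

Apply Lemma~\ref{lem:weight} and case (a) of Proposition~\ref{prop:filtration} to compute $P$ modulo $\equiv_d$. The coefficient of $u^{1-d}$ is
\begin{equation}\label{eqn:gamma1}
\gamma_1=-\sum_{\dim S=d}c_S\sum_{k\ge0}k\dim E^S_k.
\end{equation}
This is at most $0$. It vanishes exactly when $\C[X_N]=\C$ for every open stratum, that is, when $X$ is reduced along its open strata. Proposition~\ref{prop:reduced} completes the proof of (1).

Suppose that $X$ is reduced, and let $Q=\widetilde{\C[X]}/\C[X]$. The ring $\widetilde{\C[X]}$ is the product of the $B_S$ over the open strata. By Lemma~\ref{lem:stratum}, the coefficients of $u^{2-d}$ and $u^{3-d}$ in its Hilbert series are equal. The module $Q$ is supported on strata of dimension at most $d-2$, so Lemma~\ref{lem:weight} and case (b) of Proposition~\ref{prop:filtration} give
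\[
P_Q=\sum_{\dim S=d-2}c_S\sum_{k\ge0}\dim E^S_k\,(u^{2-d}-ku^{3-d})+O(u^{4-d}).
\]
Subtracting, we find
\begin{equation}\label{eqn:gamma3}
\gamma_3-\gamma_2=\sum_{\dim S=d-2}c_S\sum_{k\ge0}(k+1)\dim E^S_k.
\end{equation}
This is at least $0$. It vanishes exactly when $X$ is normal along every stratum of codimension $2$, which by (3) means that $X$ is normal. This proves (2).
\end{proof}

\end{document}
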